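\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath}

\title[Proportional embeddings of Schatten classes]{Proportional embeddings of Schatten classes: construction and free stable interpretation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\mc}{\mathcal}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{rmq}[Th]{Remark}
\newenvironment{pr}{\noindent {\bf Proof. }}{\ \ \ $\square$\medskip}
\newenvironment{prth}{\noindent {\bf Proof of the theorem. }}{\ \ \ $\square$\medskip}
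\long\def\symbolfootnote[#1]#2{\begingroup
\def\thefootnote{\fnsymbol{footnote}}\footnote[#1]{#2}\endgroup}

\begin{document}
\maketitle
\symbolfootnote[0]{{\it MSC 2020 subject classifications.} 46B07, 47B10, 60B20, 60E07, 46L54}
\symbolfootnote[0]{{\it Key words.} Schatten classes, almost isometric embeddings, random matrices, infinitely divisible distributions, rectangular free convolution}

\begin{abstract}
Johnson and Schechtman proved that $\ell_p^n$ embeds almost isometrically into $\ell_1^{Cn}$ for $1<p<2$. We prove the matrix version of their theorem: for $1\leq q<p<2$, the Schatten class $S_p^n$ is $(1+\eps)$-isomorphic to a subspace of $S_q^{Cn}$, where $C$ does not depend on $n$. When $q=1$, the constant does not depend on $p$ either, and every $2$-concave Orlicz--Schatten class embeds with absolute constants. Bounded distortion is already possible in $S_q^d$ when $d\geq(1+\eta)n$. The embeddings come from the matrix model of Benaych-Georges for the rectangular Bercovici-Pata bijection, which we make depend linearly on a matrix. In the stable case, all the nonzero elements of the range have nearly the same singular law up to a dilation, namely a rectangular free stable law.
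\end{abstract}
\tableofcontents

\section*{Introduction}
In \cite{BG07}, Benaych-Georges attached to each symmetric infinitely divisible law $\mu$ a random $d\times d'$ matrix. Apart from a Gaussian term, it is a sum of rank-one matrices with independent uniform directions, whose norms are the jumps made before time $d$ by the L\'evy process of $\mu$. He showed that its singular law, i.e.\ the uniform law on its singular values, has a deterministic limit when the dimensions grow in a fixed ratio, and that this limit can be read on the L\'evy measure. If $\mu$ is $p$-stable, a linear combination of independent copies of this matrix has a L\'evy measure which depends on the coefficients through their $\ell_p$ norm only.

We apply this idea to a problem of the local theory of Banach spaces. Stable variables give an isometric embedding of $\ell_p$ into $L_q$ for $q<p\leq 2$ \cite{BDK66}. Johnson and Schechtman \cite{JS82} obtained the optimal finite dimensional form of this fact: $\ell_p^n$ is $(1+\eps)$-isomorphic to a subspace of $\ell_1^d$ with $d$ proportional to $n$. Let now $S_p^n$ be the space of $n\times n$ matrices, normed by the $\ell_p$ norm of the singular values. Junge \cite{J00} proved that for $q<p<2$, $S_p^n$ is $(1+\eps)$-isomorphic to a subspace of $S_q^d$ for some $d=d(p,q,\eps,n)$ (see also the survey \cite{PX03}). This leaves the question whether $d$ can be taken proportional to $n$. The answer is positive for $p=2$, by Figiel, Lindenstrauss and Milman \cite{FLM77}. For $p<2$ we know of no proportional bound in the literature, even with a large constant in place of $1+\eps$.

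We answer this question: for $1\leq q<p<2$ and $0<\eps<1$,
$$S_p^n\ \overset{1+\eps}{\hookrightarrow}\ S_q^d\qquad\textrm{as soon as}\qquad d\geq C(p,q,\eps)\,n.$$
The order in $n$ is optimal, by a count of dimensions. The embedding is the random map
$$\Phi(x)=\sum_{j\geq 1}t_j\,G_j\,x\,H_j^*,$$
where the $G_j,H_j$ are independent Gaussian matrices and $(t_j)$ is a deterministic sequence. For a fixed $x$, $\Phi(x)$ is a sum of independent rank-one matrices as in \cite{BG07}, whose jumps are the products of the $t_j$'s with the singular values of $x$. For stable jumps, the list of these products is determined by $\|x\|_p$ up to a shift by $n$ places, which is negligible when $n/d$ is small.

The main work is to control all the $x$'s at once. When $x$ has small rank, the fluctuations of $\Phi(x)$ are far too large for a union bound over a space of dimension $n^2$. In sections \ref{s.model} and \ref{s.lln}, we treat the large and the small jumps separately, and obtain a law of large numbers for the singular values of $\Phi(x)$ which is uniform both in $x$ and in the sequence $(t_j)$.

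Section \ref{s.trace} deals with the trace class. There, the condition
$$d\geq C\eps^{-8}n,\qquad\textrm{with $C$ an absolute constant,}$$
suffices for all $p\in[1,2]$. By changing the L\'evy measure, we also embed all the $2$-concave Orlicz--Schatten classes, with absolute constants. This is a matrix form, in proportional dimension, of a theorem of Bretagnolle and Dacunha-Castelle \cite{BD69}. These results, like the one displayed above, hold for rectangular matrices as well.

Section \ref{s.q} deals with $S_q$. We also prove there that for every $d>n$, $S_p^n$ embeds into $S_q^d$ with distortion at most $C(p,q)^{d/(d-n)}$, which is the analogue of results of \cite{NZ01, JS03, FG11} on $\ell_p^n$. We then list the pairs $(p,q)$ for which proportional embeddings exist. In section \ref{s.free}, we identify the common singular law of the matrices $\Phi(x)$.

Besides \cite{BG07}, the proofs borrow two ideas. Replacing the Poisson jumps of a stable series by deterministic ones comes from Pisier's proof \cite{P83} of the Johnson--Schechtman theorem. The combination of a small ball estimate with a net, in section \ref{s.tight}, is the usual volumetric approach to Kashin-type embeddings, as in \cite{NZ01, FG11}. Poisson and stable constructions were first used to embed noncommutative $L_p$ spaces in \cite{J00}.

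\section{Preliminaries}
The scalar field $\K$ is $\R$ or $\C$, and $\beta\in\{1,2\}$ is its real dimension. We fix integers
$$1\leq n\leq n',\qquad 2\leq d\leq d',\qquad n\leq d,\qquad n'\leq d'.$$
Ordering the two sides is no restriction, since we may transpose. Until the end of section \ref{s.trace}, the letters $C,c,C_0,\ldots$ denote positive absolute constants.

\subsection{Matrices and nets}
We write $M_{a,b}$ for the space of $a\times b$ matrices, and $s(y)=(s_1(y)\geq s_2(y)\geq\cdots)$ for the singular values of $y$. We set $\|y\|_q=\|s(y)\|_{\ell_q}$ and $\|y\|_{(k)}=s_1(y)+\cdots+s_k(y)$. All these are norms. The space $M_{a,b}$ with the norm $\|\cdot\|_q$ is denoted by $S_q^{a,b}$, and $S_q^a=S_q^{a,a}$. An {\it isometry} is a matrix with orthonormal columns. We shall use Mirsky's inequality (see \cite{Bh97})
\begin{equation}\label{mirsky}\|s(y)-s(y')\|_1\leq\|y-y'\|_1.\end{equation}
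We shall also use {\it Abel summation}: if $\sum_{l\leq k}a_l\leq Bk$ for all $k$, then $\sum b_la_l\leq B\sum b_l$ for all nonincreasing nonnegative $(b_l)$, and likewise with both inequalities reversed.

Any subset of the unit ball of a real normed space of dimension $D$ contains a $\delta$-net with at most $(1+2/\delta)^D$ points. The next lemma is a standard consequence.

\begin{lem}\label{net}
Let $N$ be a unitarily invariant norm on $M_{n,n'}$, let $k\geq1$, and let $B$ be the set of matrices $x$ of rank at most $k$ with $N(x)\leq1$. There is $\mc N\subset B$, with at most $e^{7kn'}$ elements, such that every seminorm $N'$ satisfies $\sup_BN'\leq4\max_{\mc N}N'$.
\end{lem}

\begin{pr}
Let $r=\min(k,n)$. For $z\in M_{n,r}$, the number $N(zv^*)$ is the same for all isometries $v\in M_{n',r}$. Call it $N(z)$. We have $N(zv^*)\leq N(z)\|v\|_\infty$ for all $v\in M_{n',r}$. Hence $B$ is the set of products $zv^*$ with $N(z)\leq1$ and $\|v\|_\infty\leq1$. Take a $1/2$-net in each of these two balls, and let $\mc N$ be the set of products. It has at most $5^{4rn'}$ elements. The supremum of a seminorm on a unit ball is at most twice its maximum on a $1/2$-net, and we apply this to each factor.
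\end{pr}

\subsection{Gaussian matrices}
A {\it Gaussian vector} of $\K^a$ has independent centered $\K$-Gaussian coordinates of variance $1/a$. A {\it Gaussian matrix} has independent Gaussian vectors as columns. If $G\in M_{a,b}$ is Gaussian and $b\leq a$, then $\E\|G\|_\infty^2\leq C$. If $F$ is an $L$-Lipschitz function, for the Euclidean norm, of a finite family of independent Gaussian vectors of $\K^a$, then
\begin{equation}\label{conc}\Pp(F\geq\E F+u)\leq e^{-au^2/2L^2}\qquad(u\geq0).\end{equation}
For both facts, see \cite{DS01}. Inequality (\ref{conc}) passes to $L^1$ limits, so we may use it for functions of the series below.

Let $(g_l)$, $(h_l)$ be independent Gaussian vectors of $\K^d$ and $\K^{d'}$. For a nonnegative square summable sequence $\tau$, set
$$\Sigma(\tau)=\sum_{l\geq1}\tau_l\,g_lh_l^*.$$
The series converges almost surely and in $L^2$, and $\E\|\Sigma(\tau)\|_2^2=\|\tau\|_2^2$. By the triangle inequality,
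\begin{equation}\label{couple}\E\|\Sigma(\tau)-\Sigma(\tau')\|_1\leq\sum_l|\tau_l-\tau_l'|.\end{equation}
Conditionally on the $g_l$'s, $\Sigma(\tau)$ has the law of
\begin{equation}\label{cond}R^{1/2}\Gamma^*,\qquad\textrm{where } R=\sum_l\tau_l^2g_lg_l^*\textrm{ and }\Gamma\in M_{d',d}\textrm{ is Gaussian.}\end{equation}
As a function of $\Gamma$, this matrix is $(\Tr R)^{1/2}$-Lipschitz with values in $S_1^{d,d'}$ and $\|R\|_\infty^{1/2}$-Lipschitz with values in $S_2^{d,d'}$. Moreover $\E_\Gamma\|R^{1/2}\Gamma^*\|_2^2=\Tr R$.

\subsection{The rectangular Bercovici-Pata bijection}
The following result, which is Theorem 5.3 of \cite{BG07} in the case without Gaussian part, motivates the construction. It is used as such in section \ref{s.free} only.

\begin{Th}\label{BG}
Let $\mu$ be the law with Fourier transform $e^\psi$, where $\psi(\xi)=\int_0^\infty(\cos t\xi-1)\,\Pi(\ud t)$ and $\int\min(1,t^2)\,\Pi(\ud t)<\infty$. Let $M$ be a complex $d\times d'$ random matrix such that for all $A$,
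\begin{equation}\label{fourier}\E\, e^{i\Re\Tr A^*M}=\exp\big(d\;\E\,\psi(\Re\langle u,Av\rangle)\big),\end{equation}
with $u,v$ independent and uniform on the unit spheres of $\C^d,\C^{d'}$. When $d\to\infty$ and $d/d'\to\la\in(0,1]$, the symmetrized singular law of $M$ converges weakly in probability to the symmetric law $\Lambda_\la(\mu)$ whose rectangular $R$-transform with ratio $\la$ is $\int_0^\infty\frac{zt^2}{1-zt^2}\,\Pi(\ud t)$.
\end{Th}

\section{A linear version of the matrix model}\label{s.model}
\subsection{The trace norm of a sum of rank-one matrices}
Let $\tau$ be nonincreasing. We write $\tau^{>k}$ for the sequence obtained by replacing its first $k$ terms by zero, and we set
$$K_k(\tau)=\sum_{l\leq k}\tau_l+\sqrt k\,\|\tau^{>k}\|_2.$$
Since $\|\cdot\|_{(k)}\leq\min(\|\cdot\|_1,\sqrt k\|\cdot\|_2)$, we have
\begin{equation}\label{meanKF}\E\|\Sigma(\tau)\|_{(k)}\leq K_k(\tau)\qquad(k\leq d).\end{equation}
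For $m\leq d$, we have $m\sum_{m<l\leq d}\tau_l^2\leq m\tau_m\sum_{l\leq d}\tau_l\leq(\sum_{l\leq d}\tau_l)^2$, whence
\begin{equation}\label{Km}K_m(\tau)\leq2K_d(\tau).\end{equation}

\begin{lem}\label{mean}
Let $\tau$ be nonincreasing, let $m\leq d$, and let $D=\operatorname{diag}(\tau_1,\ldots,\tau_m)$. Then
\begin{itemize}
\item[(i)] $\E\|[g_1\cdots g_m]D\|_1\geq\sum_{l\leq m}(1-l/d)\tau_l$ and $\E\|\Sigma(\tau)\|_1\geq\sum_{l\leq d}(1-l/d)^2\tau_l$,
\item[(ii)] $cK_d(\tau)\leq\E\|\Sigma(\tau)\|_1\leq K_d(\tau)$,
\item[(iii)] $0\leq\sum_{l\leq m}\tau_l+\E\|\Sigma(\tau^{>m})\|_1-\E\|\Sigma(\tau)\|_1\leq6\sqrt{m/d}\;K_d(\tau)$.
\end{itemize}
\end{lem}

\begin{pr}
(i) Let $(o_l)$ and $(o_l')$ be the Gram--Schmidt orthonormalizations of $g_1,\ldots,g_d$ and of $h_1,\ldots,h_d$. Set $r_l=o_l^*g_l$ and $r_l'=o_l'^*h_l$. The variable $\beta d\,r_l^2$ has the $\chi^2$ law with $\beta(d-l+1)$ degrees of freedom. So the inequality $2r\geq3r^2-r^4$, valid for $r\geq0$, gives $\E r_l\geq1-l/d$. In the same way $\E r_l'\geq1-l/d'\geq1-l/d$. The first claim follows from $\|[g_1\cdots g_m]D\|_1\geq\sum_{l\leq m}\tau_lr_l$. For the second one, take the expectation in $\|\Sigma(\tau)\|_1\geq\Re\sum_{l\leq d}o_l^*\Sigma(\tau)o_l'$, and note that $\E\,o_l^*g_k=0$ for $k\neq l$.

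(ii) The upper bound is (\ref{meanKF}). By (i), $\E\|\Sigma(\tau)\|_1\geq c\sum_{l\leq d}\tau_l$. Let $v=\|\tau^{>d}\|_2^2$. If $v\leq d\tau_d^2$, then $\sqrt{dv}\leq\sum_{l\leq d}\tau_l$ and we are done. Otherwise $\tau_l^2\leq v/d$ for $l>d$. Set $S=\Sigma(\tau^{>d})$ and let $R$ be the associated matrix in (\ref{cond}). The Wick formula gives
$$\E\|S\|_4^4\leq\E\Big(2\Tr R^2+\frac{(\Tr R)^2}{d'}\Big)\leq3\,\E\Tr R^2\leq3\Big(\frac{v^2}d+3\sum_{l>d}\tau_l^4\Big)\leq\frac{12v^2}d.$$
By H\"older's inequality, $v=\E\|S\|_2^2\leq(\E\|S\|_1)^{2/3}(\E\|S\|_4^4)^{1/3}$. Thus $\E\|S\|_1\geq c\sqrt{dv}$. Finally $\E\|\Sigma(\tau)\|_1\geq\E\|S\|_1$ by Jensen's inequality.

(iii) Write $\Sigma(\tau)=L+S$ with $S=\Sigma(\tau^{>m})$. The first inequality is the triangle inequality. Let $P,Q$ be the orthogonal projections onto the spans of $g_1,\ldots,g_m$ and of $h_1,\ldots,h_m$. They are independent of $S$, and pinching gives
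$$\|L+S\|_1\geq\|L+PSQ\|_1+\|(1-P)S(1-Q)\|_1.$$
By Jensen's inequality and (i), the first term on the right has mean at least $(1-2m/d)\sum_{l\leq m}\tau_l$. The second one is at least $\|S\|_1-\|PS\|_1-\|SQ\|_1$. Both $\E\|PS\|_1$ and $\E\|SQ\|_1$ are at most $\sqrt m\sqrt{m/d}\,\|\tau^{>m}\|_2$. We conclude with (\ref{Km}).
\end{pr}

\subsection{The random map}
Let $t=(t_j)_{j\geq1}$ be nonincreasing, nonnegative and square summable, with $t_1>0$. Let $G_j\in M_{d,n}$ and $H_j\in M_{d',n'}$ be independent Gaussian matrices. We define
$$\Phi(x)=\sum_{j\geq1}t_jG_jxH_j^*,\qquad N(x)=\E\|\Phi(x)\|_1\qquad(x\in M_{n,n'}).$$
The series converges almost surely on a basis, so $\Phi$ is a random linear map from $M_{n,n'}$ to $M_{d,d'}$.

Take a singular value decomposition $x=\sum_{a\leq n}s_ae_af_a^*$. Order the pairs $(j,a)$ by decreasing $t_js_a$, and break ties by increasing $j+a$, then by increasing $j$. Let $(j_l,a_l)$ be the $l$-th pair, and set
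$$\tau_l=t_{j_l}s_{a_l},\qquad g_l=G_{j_l}e_{a_l},\qquad h_l=H_{j_l}f_{a_l}.$$
We call $\tau=\tau(x)$ the sequence of {\it jumps} of $x$. The $g_l$'s and the $h_l$'s are independent Gaussian vectors, and $\Phi(x)=\Sigma(\tau)$. In particular, $N$ is a unitarily invariant norm, and lemma \ref{mean} gives
\begin{equation}\label{NK}cK_d(\tau(x))\leq N(x)\leq K_d(\tau(x)).\end{equation}

Call {\it diagram} a finite set of pairs which, together with $(j,a)$, contains all the pairs $(j',a')$ with $j'\leq j$ and $a'\leq a$. The first $k$ pairs in the above order form a diagram. There are at most $2^k$ diagrams with $k$ elements.

Let $\Omega_G$ be the event that $\sum_{j\leq J}\|G_j\|_\infty^2\leq C_0J$ for all $J\geq1$, and define $\Omega_H$ similarly. The square root of this sum is $1$-Lipschitz, with mean at most $C\sqrt J$. By (\ref{conc}), we can therefore choose $C_0$ so that each of the two events fails with probability at most $\sum_Je^{-4dJ}\leq2e^{-4d}$. On $\Omega_G$, every diagram $Y$ satisfies
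\begin{equation}\label{diagram}\sum_{(j,a)\in Y}\|G_j\|_\infty^2\leq C_0|Y|.\end{equation}
The same holds for the $H_j$'s on $\Omega_H$. Apply Abel summation to the sequences $\tau_l1_{l\leq k}$ and $\min(\tau_l,\tau_k)^2$. We obtain, for all $x$ and $k$,
\begin{align}
\Big\|\sum_{l\leq k}\tau_lg_lh_l^*\Big\|_1&\leq C_0K_k(\tau)&&\textrm{on }\Omega_G\cap\Omega_H,\label{large}\\
k\sum_{l>k}\tau_l^2|g_l|^2&\leq C_0K_k(\tau)^2&&\textrm{on }\Omega_G.\label{small}
\end{align}

\begin{propo}\label{upper}
Let $k\leq d$, and let $N_k$ be a unitarily invariant norm such that $K_k(\tau(x))\leq N_k(x)$ for all $x$. On $\Omega_G\cap\Omega_H$, outside an event of probability at most $e^{-5kd'}$, we have
$$\|\Phi(x)\|_{(k)}\leq CN_k(x)\qquad\textrm{for all $x$ of rank at most $k$.}$$
\end{propo}

\begin{pr}
Let $x$ belong to the set $\mc N$ given by lemma \ref{net} for $N_k$ and $k$. Condition on the $G_j$'s and suppose that $\Omega_G$ holds. Then $\Sigma(\tau^{>k})$ has the law (\ref{cond}), with $k\Tr R\leq C_0$ by (\ref{small}). Its norm $\|\cdot\|_{(k)}$ has mean at most $\sqrt{C_0}$, and is a $\sqrt{C_0/k}$-Lipschitz function of $\Gamma$. By (\ref{conc}), it exceeds $6\sqrt{C_0}$ with probability at most $e^{-12kd'}$. A union bound and (\ref{large}) give $\|\Phi(x)\|_{(k)}\leq C$ on $\mc N$, and lemma \ref{net} concludes.
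\end{pr}

\section{A uniform law of large numbers}\label{s.lln}
In this section, $\delta$ is smaller than an absolute constant, which we do not name, and
\begin{equation}\label{delta}n\leq\delta d,\qquad n'\leq\delta d',\qquad m=\lceil\sqrt\delta\,d\rceil.\end{equation}
Note that $\delta d\geq1$, so that $\sqrt d\leq m\leq2\sqrt\delta\,d$.

\begin{Th}\label{lln}
For every sequence $t$, with probability at least $1-Ce^{-\sqrt d}$,
$$\|s(\Phi(x))-\E s(\Phi(x))\|_1\leq C\delta^{1/8}N(x)\qquad\textrm{for all }x\in M_{n,n'}.$$
In particular, $\big|\|\Phi(x)\|_1-N(x)\big|\leq C\delta^{1/8}N(x)$ for all $x$.
\end{Th}

Since $d\geq1/\delta$, this probability is positive. The proof needs two lemmas. Together, they show that the vectors which carry the $m$ largest jumps can be replaced by orthonormal ones. For some $x$ these vectors may be linearly dependent, so the comparison has to be made in an averaged sense.

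\begin{lem}\label{frames}
On $\Omega_G\cap\Omega_H$, outside an event of probability at most $4e^{-\sqrt d}$, the following holds with $\eta=C\delta^{1/4}$. For all $x$, all singular value decompositions of $x$ and all $k\leq m$, both $X_k=[g_1\cdots g_k]$ and $X_k=[h_1\cdots h_k]$ satisfy
\begin{equation}\label{nearly}\sum_{i\leq k}(s_i(X_k)-1)^2\leq\eta^2k.\end{equation}
\end{lem}

\begin{pr}
We treat the $g_l$'s. For the $h_l$'s, replace $(d,n)$ by $(d',n')$ as dimensions of the vectors. Consider a diagram $Y$ with $k$ elements, and an orthonormal family $e=(e_a)_{a\leq\min(k,n)}$ of $\K^n$. Let $X(Y,e)$ be the matrix with columns $G_je_a$, $(j,a)\in Y$. It is a Gaussian $d\times k$ matrix.

The function $F(X)=(\sum_i(s_i(X)-1)^2)^{1/2}$ is the Euclidean distance from $X$ to the set of isometries, so it is $1$-Lipschitz. Moreover
$$\E F(X)^2\leq\E\|X^*X-1\|_2^2\leq k(k+1)/d\leq4\sqrt\delta\,k.$$
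Hence $F(X(Y,e))>(2+u)\delta^{1/4}\sqrt k$ with probability at most $\exp(-u^2\sqrt\delta\,kd/2)$.

Let $e$ run over a $\delta$-net of the set of orthonormal families, for the distance $\max_a|e_a-e_a'|$. The number of pairs $(Y,e)$ is at most $2^k(3/\delta)^{2kn}\leq\exp(C\sqrt\delta\,kd)$. For $u$ a large constant, the probability that one of them fails, for some $k$, is at most $\sum_ke^{-\sqrt\delta kd}\leq2e^{-\sqrt d}$. By (\ref{diagram}), moving $e$ by $\delta$ moves $X(Y,e)$ by at most $\delta\sqrt{C_0k}$ in Euclidean norm. So the bound extends to all $e$.
\end{pr}

\begin{lem}\label{ortho}
Let $X$ have $m$ columns and at least $m$ rows, and let $X_k$ consist of its first $k$ columns. Suppose that (\ref{nearly}) holds for all $k\leq m$, with $0<\eta\leq1/2$. Let $D=\operatorname{diag}(\tau_1\geq\cdots\geq\tau_m\geq0)$, and let $O$ be an isometry such that $XD=O\,((XD)^*XD)^{1/2}$. Then
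$$\|XD^{1/2}\|_2^2\leq(1+\eta)^2\Tr D,\qquad\|(X-O)D^{1/2}\|_2^2\leq13\eta\Tr D.$$
\end{lem}

\begin{pr}
We have $\|X_k\|_2^2\leq(1+\eta)^2k$ for all $k$, so the first bound follows by Abel summation. Next,
\begin{equation}\label{polar}\|(X-O)D^{1/2}\|_2^2=\|XD^{1/2}\|_2^2+\Tr D-2\|XD\|_1.\end{equation}
It thus suffices to show that $\|XD\|_1\geq(1-5\eta)\Tr D$.

Let $\tilde X$ be obtained by placing $\eta I_m$ under $X$. Let $r_1,\ldots,r_m>0$ be the diagonal entries of the triangular factor in its QR decomposition. Then $\prod_{l\leq k}r_l^2=\prod_{i\leq k}(s_i(X_k)^2+\eta^2)$. By considering the cases $s\geq1/2$ and $s<1/2$, one checks that
$$\tfrac12\log(s^2+\eta^2)\geq-2|s-1|-4(s-1)^2\log(1/\eta)\qquad(s\geq0).$$
Hence $\sum_{l\leq k}\log r_l\geq-4\eta k$, and the inequality between the arithmetic and geometric means gives $\sum_{l\leq k}r_l\geq(1-4\eta)k$. By Abel summation,
$$\|XD\|_1+\eta\Tr D\geq\|\tilde XD\|_1\geq\sum_lr_l\tau_l\geq(1-4\eta)\Tr D.$$
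\end{pr}

\begin{prth}
Each $x$ can be written $zv^*$, with $z\in M_{n,n}$ and $v\in M_{n',n}$ an isometry. Let $\mc Z$ be a $\delta$-net of $\{N(z)=1\}$, with $N(z)$ as in the proof of lemma \ref{net}. Let $\mc V$ be a $\delta$-net of the set of isometries, for the operator norm. For $\epsilon\in\{\pm1\}^d$, set $F_\epsilon(y)=\sum_i\epsilon_is_i(y)$. By (\ref{mirsky}), $F_\epsilon$ is $1$-Lipschitz on $S_1^{d,d'}$. Since $\delta\log(3/\delta)\leq3/2$ and $\delta d\geq1$, we can arrange that
\begin{equation}\label{count}2^d|\mc Z|\leq e^{4\delta d^2},\qquad2^d|\mc Z||\mc V|\leq e^{7\delta dd'}.\end{equation}

Fix a singular value decomposition of each $z\in\mc Z$. It induces one of $x=zv^*$, for which $\tau$ and the $g_l$'s do not depend on $v$. By (\ref{Km}) and (\ref{NK}), $K_m(\tau)\leq C$. Write
$$\Phi(x)=XDX'^*+S,$$
with $X=[g_1\cdots g_m]$, $X'=[h_1\cdots h_m]$, $D=\operatorname{diag}(\tau_1,\ldots,\tau_m)$ and $S=\Sigma(\tau^{>m})$. Let $O$ and $O'$ be the isometries associated with $XD$ and $X'D$ as in lemma \ref{ortho}, chosen as measurable functions of these matrices. Set $W=ODO'^*+S$.
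\begin{enumerate}
\item {\it $\Phi(x)$ is close to $W$.} We have
$$\|\Phi(x)-W\|_1\leq\|(X-O)D^{1/2}\|_2\|X'D^{1/2}\|_2+(\Tr D)^{1/2}\|(X'-O')D^{1/2}\|_2.$$
On the event of lemma \ref{frames}, this is at most $C\delta^{1/8}$ for all $x$ in the net, by lemma \ref{ortho}. By (\ref{polar}) and lemma \ref{mean} (i), we also have $\E\|(X-O)D^{1/2}\|_2^2\leq2(m/d)\Tr D$, and the same for $X'$. Hence $\E\|\Phi(x)-W\|_1\leq C\delta^{1/4}$.

\item {\it Concentration in the $h_l$'s.} Condition on the $G_j$'s and on $X'$, and suppose that $\Omega_G$ holds. Then $S$ has the law (\ref{cond}), with $\Tr R\leq C/m$ by (\ref{small}). Let $B$ be the conditional mean of $F_\epsilon(W)$. By (\ref{conc}), $F_\epsilon(W)\geq B+u$ with conditional probability at most $e^{-cd'mu^2}$.

The law (\ref{cond}) is invariant under right multiplication by unitary matrices. So $B$ does not change if we replace $O'$ by a fixed isometry $O_0$. It therefore depends on $(z,\epsilon)$ and on the $G_j$'s, but not on $v$.

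\item {\it Concentration in the $g_l$'s.} Denoting by $\E_h$ the integration over the $h_l$'s, we have
$$B=\E_hF_\epsilon\Big(ODO_0^*+\sum_{l>m}\tau_lg_lh_l^*\Big).$$
Condition on $X$. Changing $(g_l)_{l>m}$ into $(\tilde g_l)_{l>m}$ changes $B$ by at most $\sum_{l>m}\tau_l|g_l-\tilde g_l|$. So $B$ is a Lipschitz function of these vectors, with constant $\|\tau^{>m}\|_2\leq C/\sqrt m$. By left invariance of the law of $S$, its conditional mean does not depend on $O$, hence equals $\E F_\epsilon(W)$. Thus $B\geq\E F_\epsilon(W)+u$ with probability at most $e^{-cdmu^2}$.

\item {\it Conclusion.} Take $u=C_1\delta^{1/4}$, so that $mu^2\geq C_1^2\delta d$. We use a union bound over $(z,v,\epsilon)$ in step 2, and over $(z,\epsilon)$ in step 3. For $C_1$ large, (\ref{count}) shows that the total probability of failure is at most $2e^{-\delta d^2}\leq2e^{-d}$. With step 1, we get for all $x$ in the net
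$$\|s(\Phi(x))-\E s(\Phi(x))\|_1=\max_\epsilon\big(F_\epsilon(\Phi(x))-\E F_\epsilon(\Phi(x))\big)\leq C\delta^{1/8}.$$
Every $x$ with $N(x)=1$ satisfies $N(x-x')\leq2\delta$ for some $x'$ in the net. By (\ref{NK}), proposition \ref{upper} applies with $k=d$ and $N_d=N/c$, and gives $\|\Phi(x-x')\|_1\leq C\delta$. Also $\E\|\Phi(x-x')\|_1\leq2\delta$. We conclude by (\ref{mirsky}) and homogeneity.
\end{enumerate}
\end{prth}

\section{Embeddings into the trace class}\label{s.trace}
By theorem \ref{lln}, the space $(M_{n,n'},N)$ embeds almost isometrically into $S_1^{d,d'}$, whatever the sequence $t$. It remains to compute $N$. Given a L\'evy measure $\Pi$ on $(0,\infty)$, let $\om$ be the nonincreasing function on $(0,\infty)$ which sends the Lebesgue measure to $d\cdot\Pi$ (away from the value $0$). We shall take
\begin{equation}\label{weights}t_j=\int_{j-1}^j\om(u)\,\ud u.\end{equation}

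\subsection{Stable jumps and Schatten classes}
\begin{Th}\label{main1}
There is an absolute constant $C$ with the following property. Let $1\leq p\leq2$ and $0<\eps<1$. If $d\geq C\eps^{-8}n$ and $d'\geq C\eps^{-8}n'$, then $S_p^{n,n'}$ is $(1+\eps)$-isomorphic to a subspace of $S_1^{d,d'}$.
\end{Th}

For $1<p<2$, we use the stable L\'evy measure $\Pi(\ud t)=p\,t^{-1-p}\ud t$, that is
\begin{equation}\label{stable}\om(u)=(d/u)^{1/p}.\end{equation}
The next lemma says that the jumps of $x$ hardly depend on anything but $\|x\|_p$.

\begin{lem}\label{jumps}
Let $t$ be given by (\ref{weights}) and (\ref{stable}), let $\|x\|_p=1$ and $\tau=\tau(x)$. For all $k\geq1$,
$$\tau_k\geq\om(k+n),\qquad\sum_{l\leq k}\tau_l\leq\int_0^k\om=\sum_{l\leq k}t_l.$$
For all $k>n$,
$$\sum_{l\leq k}\tau_l\geq\sum_{l\leq k}t_l-n\,\om(k-n),\qquad\sum_{l>k}|\tau_l-t_l|\leq2n\,\om(k-n).$$
\end{lem}

\begin{pr}
Define $f(u,a)=s_a\om(u)$ on $(0,\infty)\times\{1,\ldots,n\}$. The jumps of $x$ are the means of $f$ over the cells $(j-1,j]\times\{a\}$. For $b>0$, the set $\{f\geq\om(b)\}$ is the union of the intervals $(0,bs_a^p]\times\{a\}$. It has measure $b$, so $\om$ is the decreasing rearrangement of $f$. This gives the upper bound for $\sum_{l\leq k}\tau_l$.

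The same set contains more than $b-n$ cells and meets fewer than $b+n$ cells. Taking $b=k+n$, we get $\tau_k\geq\om(k+n)$. Taking $b=k-n$, we get $\tau_k\leq\om(k-n)$ and $\sum_{l\leq k}\tau_l\geq\int_0^{k-n}\om$, whence the third inequality. Finally, for $l>n$, both $\tau_l$ and $t_l$ lie in $[\om(l+n),\om(l-n)]$, and the sum of the lengths of these intervals telescopes.
\end{pr}

\begin{prth}
The norms $\|\cdot\|_p$ on $M_{n,n'}$ depend continuously on $p$, so we may suppose $1<p<2$. Assume (\ref{delta}), and set $N_*=\E\|\Sigma(t)\|_1$. Let $\|x\|_p=1$ and $\tau=\tau(x)$. Apply lemma \ref{mean} (iii) to $\tau$ and to $t$, and (\ref{couple}) to $\tau^{>m}$ and $t^{>m}$. With lemma \ref{jumps}, we obtain
$$|N(x)-N_*|\leq3n\,\om(m-n)+6\sqrt{m/d}\,\big(K_d(\tau)+K_d(t)\big).$$
Since $n\leq\sqrt\delta\,m\leq m/2$,
$$n\,\om(m-n)\leq\frac n{m-n}\int_0^m\om\leq2\sqrt\delta\,K_d(t).$$
By lemma \ref{mean} (ii), it follows that $|N(x)-N_*|\leq C\delta^{1/4}(N(x)+N_*)$, and so $|N(x)-N_*|\leq C\delta^{1/4}N_*$. By theorem \ref{lln}, with positive probability,
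$$\big|\,\|\Phi(x)\|_1-N_*\|x\|_p\,\big|\leq C\delta^{1/8}N_*\|x\|_p\qquad\textrm{for all }x.$$
No constant depends on $p$. It suffices to take $\delta=c\eps^8$.
\end{prth}

\subsection{General L\'evy measures and Orlicz--Schatten classes}
Let $M:[0,\infty)\to[0,\infty)$ be a nonzero convex function such that $M(0)=0$ and $M(s)/s^2$ is nonincreasing. This is the case for $2$-concave Orlicz functions. The Orlicz--Schatten class $S_M^{n,n'}$ is $M_{n,n'}$ with the norm
$$\|x\|_M=\inf\Big\{\rho>0\,;\ \sum_aM(s_a(x)/\rho)\leq1\Big\}.$$

\begin{Th}\label{orlicz}
There is an absolute constant $C$ such that for every such $M$, if $d\geq Cn$ and $d'\geq Cn'$, then $S_M^{n,n'}$ is $C$-isomorphic to a subspace of $S_1^{d,d'}$.
\end{Th}

\begin{pr}
Set $\chi(u)=\min(u,u^2)$. We first choose a L\'evy measure. The function $\varphi(s)=M(s)/s$ is nondecreasing and $\varphi(s)/s$ is nonincreasing. So the least concave majorant $\tilde\varphi$ of $\varphi$ is nondecreasing and at most $2\varphi$. Define $b_0,b_1$ by $M(b_0)=1/(2n)$ and $M(b_1)=1$, and choose $J$ with $2^Jb_0\geq b_1$. Let $\varphi_1$ vanish at $0$, agree with $\tilde\varphi$ at $b_0,2b_0,\ldots,2^Jb_0$, be affine in between, and be constant afterwards.

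The function $\varphi_1$ is concave, so it is a finite positive combination of functions $\min(1,us)$. Hence $M_1(s):=s\varphi_1(s)=\int\chi(us)\,\Pi(\ud u)$ for a finitely supported measure $\Pi$. We have $M_1\leq2M$ everywhere, and $M_1\geq M/2$ on $[b_0,b_1]$. Therefore
$$\|x\|_M=1\quad\Longrightarrow\quad\frac14\leq\sum_aM_1(s_a(x))\leq2.$$

Define $t$ by (\ref{weights}), and note that $\int_0^\infty\chi(s\om)=d\,M_1(s)$. There is a convex function between $\chi$ and $2\chi$, equal to $u^2$ on $[0,1]$ and to $2u-1$ beyond. So Jensen's inequality gives $\sum_j\chi(st_j)\leq2d\,M_1(s)$. Conversely, $\om\leq t_j$ on $(j,j+1)$, and $\int_0^1\chi(s\om)\leq st_1\leq\chi(st_1)+1$. So $d\,M_1(s)\leq2\sum_j\chi(st_j)+1$.

Let $\|x\|_M=1$ and $n\leq d/8$. Summing over the singular values of $x$, we find that its jumps satisfy
$$d/16\leq\sum_l\chi(\tau_l)\leq4d.$$
The upper bound gives $\sum_{l\leq d}\tau_l\leq5d$. Hence $\tau_l\leq5$ and $\tau_l^2\leq5\chi(\tau_l)$ for $l>d$, and $K_d(\tau)\leq10d$. The lower bound and the inequality $\sum_l\chi(\tau_l)\leq K_d(\tau)+K_d(\tau)^2/d$ give $K_d(\tau)\geq cd$. By (\ref{NK}), $N/d$ and $\|\cdot\|_M$ are equivalent with absolute constants. We conclude by theorem \ref{lln}, with $\delta$ a small absolute constant.
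\end{pr}

\section{Embeddings into $S_q$}\label{s.q}
From now on, $1\leq q<p<2$, the sequence $t$ is given by (\ref{weights}) and (\ref{stable}), and the constants may depend on $p$ and $q$. By lemma \ref{jumps}, the jumps of a matrix with $\|x\|_p=1$ satisfy $\tau_l\leq l^{-1}\int_0^l\om\leq C\om(l)$. Since $1<p<2$, it follows that
\begin{equation}\label{Kk}K_k(\tau(x))\leq Ck\,\om(k)\|x\|_p\qquad\textrm{for all $k$ and $x$.}\end{equation}
The same bound holds for $K_k(t)$, because $t$ is the sequence of jumps of a rank-one matrix of norm one.

\subsection{Almost isometric embeddings}
\begin{Th}\label{main2}
For $1\leq q<p<2$, there are constants $C,\kappa$, depending only on $p$ and $q$, with the following property. If $0<\eps<1$, $d\geq C\eps^{-\kappa}n$ and $d'\geq C\eps^{-\kappa}n'$, then $S_p^{n,n'}$ is $(1+\eps)$-isomorphic to a subspace of $S_q^{d,d'}$.
\end{Th}

Theorem \ref{lln} controls the singular values in $\ell_1$. To pass to $\ell_q$, we need a bound on the largest ones. The next lemma provides it, and does not assume (\ref{delta}).

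\begin{lem}\label{weak}
With probability at least $1-8e^{-4d}$, we have
$$s_k(\Phi(x))\leq C\om(k)\|x\|_p\qquad\textrm{for all $k\leq d$ and all }x\in M_{n,n'}.$$
\end{lem}

\begin{pr}
We work on $\Omega_G\cap\Omega_H$. By (\ref{Kk}) and proposition \ref{upper}, outside an event of probability at most $2e^{-5d'}$, for all $k\leq d$,
\begin{equation}\label{head}\|\Phi(x)\|_{(k)}\leq Ck\,\om(k)\|x\|_p\qquad\textrm{if $x$ has rank at most $k$.}\end{equation}

Let now $x$ have rank at most $r$, with $\|x\|_\infty\leq1$. Given the $G_j$'s, $\Phi(x)$ has the law (\ref{cond}) with $R=\sum_jt_j^2G_jxx^*G_j^*$. Set $b^2=C_0\sum_jt_j^2\leq C\om(1)^2$. On $\Omega_G$, Abel summation gives $\|R\|_\infty\leq b^2$ and $\Tr R\leq rb^2$. By (\ref{conc}), $\|\Phi(x)\|_2>6b\sqrt r$ with conditional probability at most $e^{-12rd'}$. Apply lemma \ref{net} to the operator norm. Outside another event of probability at most $2e^{-5d'}$, we get for all $r$
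\begin{equation}\label{tail}\|\Phi(x)\|_2\leq C\om(1)\sqrt r\,\|x\|_\infty\qquad\textrm{if $x$ has rank at most $r$.}\end{equation}

Finally, let $\|x\|_p=1$ and $k\leq d$. Split the singular value decomposition as $x=x'+\sum_{i\geq0}x_i$, where $x'$ carries the indices $a\leq k$ and $x_i$ the indices $2^ik<a\leq2^{i+1}k$. The matrix $x_i$ has rank at most $2^ik$ and operator norm at most $(2^ik)^{-1/p}$. By (\ref{tail}),
$$\|\Phi(x_i)\|_{(k)}\leq\sqrt k\,\|\Phi(x_i)\|_2\leq Ck\,\om(k)\,2^{i(1/2-1/p)}.$$
This is summable in $i$, since $p<2$. Applying (\ref{head}) to $x'$, we obtain $ks_k(\Phi(x))\leq\|\Phi(x)\|_{(k)}\leq Ck\,\om(k)$.
\end{pr}

\begin{prth}
Assume (\ref{delta}) and set $\sigma=\E s(\Sigma(t))\in\R^d$. By (\ref{meanKF}), (\ref{Kk}) and lemma \ref{mean} (ii),
\begin{equation}\label{profile}\sigma_k\leq C\om(k),\qquad d^{-1/q}\|\sigma\|_q\geq d^{-1}\|\sigma\|_1\geq c.\end{equation}
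Let $\|x\|_p=1$. By (\ref{mirsky}), (\ref{couple}) and lemma \ref{jumps} with $k=2n$,
$$\|\E s(\Phi(x))-\sigma\|_1\leq\sum_l|\tau_l-t_l|\leq2\int_0^{2n}\om+2n\,\om(n)\leq Cd\,\delta^{1-1/p}.$$
Also $N(x)\leq Cd$, by (\ref{NK}) and (\ref{Kk}). On the events of theorem \ref{lln} and lemma \ref{weak}, the vector $u=s(\Phi(x))-\sigma$ therefore satisfies
$$d^{-1}\|u\|_1\leq C(\delta^{1/8}+\delta^{1-1/p}),\qquad|u_k|\leq C\om(k).$$
The second bound gives $d^{-1/r}\|u\|_r\leq C$ for $r=(p+q)/2$. We interpolate between $\ell_1$ and $\ell_r$ by H\"older's inequality. This gives $\gamma=\gamma(p,q)>0$ such that, with probability at least $1-Ce^{-\sqrt d}$,
\begin{equation}\label{rigid}\sup_{\|x\|_p=1}d^{-1/q}\|s(\Phi(x))-\sigma\|_q\leq C\delta^\gamma.\end{equation}
By (\ref{profile}), $\Phi/\|\sigma\|_q$ is the required embedding when $\delta=c\eps^{1/\gamma}$.
\end{prth}

\subsection{Embeddings with few extra dimensions}\label{s.tight}
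In this subsection, $n'=n$ and $d'=d$.

\begin{Th}\label{tight}
For $1\leq q<p<2$, there is $C=C(p,q)$ such that for all $d>n$, $S_p^n$ is $C^{d/(d-n)}$-isomorphic to a subspace of $S_q^d$.
\end{Th}

\begin{lem}\label{ball}
If $\|x\|_p=1$, then $\Pp(\|\Phi(x)\|_1\leq\rho d)\leq(C\rho)^{\beta d^2}$ for all $\rho>0$.
\end{lem}

\begin{pr}
By lemma \ref{jumps}, $\tau_l\geq\om(5d)\geq1/5$ for $l\leq4d$. So the matrix $R$ of (\ref{cond}) satisfies $R\geq A/25$, where $A=\sum_{l\leq4d}g_lg_l^*$. Conditionally on the $g_l$'s, the density of $\Phi(x)$ on $\R^{\beta d^2}$ is thus at most
$$(Cd)^{\beta d^2/2}(\det A)^{-\alpha},\qquad\textrm{where }\alpha=\beta d/2\geq1.$$
By Gram--Schmidt, $\det A=\prod_{i=0}^{d-1}(\xi_i/\alpha)$, where the $\xi_i$'s are independent Gamma variables with parameters $\beta(4d-i)/2\geq3\alpha$. Write such a parameter as $a+\alpha$, so that $a\geq\alpha+1$. By log-convexity of the Gamma function,
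$$\E(\xi_i/\alpha)^{-\alpha}=\frac{\alpha^\alpha\,\Gamma(a)}{\Gamma(a+\alpha)}\leq\frac{\alpha^\alpha}{(a-1)^\alpha}\leq1.$$
Hence the unconditional density of $\Phi(x)$ is at most $(Cd)^{\beta d^2/2}$.

Urysohn's inequality (see \cite{P89}) bounds the volume radius of a convex body by half its mean width. For the body $\{\|y\|_1\leq\rho d\}$, this bound is $\rho d\,\E\|G\|_\infty/\E\|G\|_2\leq C\rho\sqrt d$, where $G\in M_{d,d}$ is Gaussian. The Euclidean unit ball of $\R^{\beta d^2}$ has volume at most $(C/d)^{\beta d^2}$. So the body has volume at most $(C\rho/\sqrt d)^{\beta d^2}$, and the lemma follows.
\end{pr}

\begin{prth}
On the event of lemma \ref{weak}, we have $\|\Phi(x)\|_q\leq Cd^{1/q}\|x\|_p$ and $\|\Phi(x)\|_1\leq C_1d\|x\|_p$ for all $x$, with $C_1\geq1$. Let $C_2\geq1$ be the constant of lemma \ref{ball}, and set
$$\rho=(6eC_1C_2)^{-d/(d-n)}.$$
Take a $\rho/(2C_1)$-net of the unit sphere of $S_p^n$, with at most $(6C_1/\rho)^{\beta n^2}$ points. Since $1-n^2/d^2\geq(d-n)/d$, the probability that $\|\Phi(x)\|_1\leq\rho d$ at one of these points is at most
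$$\big(6C_1C_2\,\rho^{1-n^2/d^2}\big)^{\beta d^2}\leq e^{-\beta d^2}.$$
Now $8e^{-4d}+e^{-\beta d^2}<1$. So with positive probability, both upper bounds hold, and all the $x$'s of the unit sphere satisfy $d^{-1/q}\|\Phi(x)\|_q\geq d^{-1}\|\Phi(x)\|_1\geq\rho/2$.
\end{prth}

\subsection{The admissible exponents}
\begin{cor}
Let $1\leq p,q<\infty$ be arbitrary. There is $C$ such that, for all $n$, $S_p^n$ is $C$-isomorphic to a subspace of $S_q^{d}$ for some $d\leq Cn$, if and only if $p=q$ or $q<p\leq2$.
\end{cor}

\begin{pr}
By \cite[Example 3.3]{FLM77}, the largest dimension of a $2$-Euclidean subspace of $S_r^d$ is of order $d^2$ for $r\leq2$, and of order $d^{1+2/r}$ for $2\leq r<\infty$. This gives the sufficiency for $q<p=2$, and theorem \ref{main2} gives it for $q<p<2$.

Conversely, $S_q$ has type $\min(q,2)$ and cotype $\max(q,2)$ \cite{TJ74}, and $S_p^n$ contains $\ell_p^n$. So $\min(q,2)\leq p\leq\max(q,2)$, and it remains to exclude the case $2\leq p<q$. By Milman's form of Dvoretzky's theorem (see \cite{FLM77}), a $K$-Euclidean space of dimension $k$ has a $2$-Euclidean subspace of dimension at least $ck/K^2$. An embedding would thus force $n^{1+2/p}=O(n^{1+2/q})$, which is false.
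\end{pr}

\section{The range of the embedding and rectangular free stable laws}\label{s.free}
Here $\K=\C$. Let $\mu_p$ be the symmetric $p$-stable law associated with $\Pi(\ud t)=p\,t^{-1-p}\ud t$ in theorem \ref{BG}. The rectangular $R$-transform of $\Lambda_\la(\mu_p)$ is
$$\int_0^\infty\frac{zt^2}{1-zt^2}\,\Pi(\ud t)=-\frac{\pi p/2}{\sin(\pi p/2)}\,(-z)^{p/2}.$$
Let $\nu_{p,\la}$ be the image of $\Lambda_\la(\mu_p)$ by the absolute value. We denote by $\mu_{|y|}$ the singular law of $y\in M_{d,d'}$, and by $W_q$ the Wasserstein distance of order $q$.

\begin{Th}
Let $1\leq q<p<2$. Suppose that $n/d\to0$, $n'/d'\to0$ and $d/d'\to\la\in(0,1]$. Then
$$\sup_{\|x\|_p=1}W_q\big(\mu_{|\Phi(x)|},\nu_{p,\la}\big)\longrightarrow0\qquad\textrm{in probability.}$$
In particular, $d^{-1}\|\Phi(x)\|_q^q$ converges in probability to $\int t^q\,\nu_{p,\la}(\ud t)$, uniformly on the unit sphere of $S_p^{n,n'}$.
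\end{Th}

\begin{pr}
Let $\nu_d$ be the uniform law on $\sigma_1,\ldots,\sigma_d$. By (\ref{rigid}), it suffices to show that $W_q(\nu_d,\nu_{p,\la})\to0$. By (\ref{profile}), the $\nu_d$'s have bounded moments of some order larger than $q$, so weak convergence is enough. When $n=n'=1$, we have $\Phi(1)=\Sigma(t)$, and (\ref{rigid}) applies with $\delta=1/d$. It is therefore enough to prove that the singular law of $\Sigma(t)$ converges weakly in probability to $\nu_{p,\la}$.

Write $g_l=|g_l|u_l$ and $h_l=|h_l|v_l$. Let $T_1<T_2<\cdots$ be the points of an independent Poisson process of rate one. The $\om(T_l)$'s form a Poisson process with intensity $d\cdot\Pi$. So the matrix $M=\sum_l\om(T_l)u_lv_l^*$ satisfies (\ref{fourier}). We have
$$M-\Sigma(t)=\sum_l(\om(T_l)-t_l)\,u_lv_l^*+\sum_lt_l(1-|g_l||h_l|)\,u_lv_l^*.$$

The formula $\E T_l^{-a}=\Gamma(l-a)/\Gamma(l)$ gives $\E|T_l^{-1/p}-l^{-1/p}|\leq Cl^{-1/p-1/2}$, which is summable. Moreover $\sum_l|t_l-\om(l)|\leq t_1\leq Cd^{1/p}$. So the first sum has mean trace norm at most $Cd^{1/p}$.

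The terms of the second sum are orthogonal in $L^2$, and $\E(1-|g_l||h_l|)^2\leq C/d$. So its mean trace norm is at most $\sqrt d\,(Cd^{-1}\sum_lt_l^2)^{1/2}\leq Cd^{1/p}$.

Thus $d^{-1}\E\|M-\Sigma(t)\|_1\to0$, and we conclude by (\ref{mirsky}) and theorem \ref{BG}.
\end{pr}

\begin{rmq}[Comparison with Dvoretzky's theorem]
The range of $\Phi$ has dimension $nn'$, which can be a fixed proportion of $dd'$ if one allows a small fixed error. It thus plays for the rectangular free stable laws the role that a random subspace of proportional dimension plays for the rectangular Gaussian law of \cite{BG07}. The latter gives the Euclidean sections of $S_q^{d,d'}$, and the former its $S_p$ sections.
\end{rmq}

\subsubsection*{Question}
We have not tried to optimize the exponent $8$ in theorem \ref{main1}, and we do not know its best value. Can the distortion in theorem \ref{tight} be bounded by a power of $d/(d-n)$?

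\end{document}
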